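\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\ZZ{\mathbb{Z}}
\def\RR{\mathbb{R}}
\def\KK{\mathbb{K}}
\def\MC{\mathrm{MC}}
\def\MH{\mathrm{MH}}
\def\Tor{\mathrm{Tor}}
\def\Ext{\mathrm{Ext}}
\def\Cay{\mathrm{Cay}}

\title{Hyperbolic groups have diagonal Cayley graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every hyperbolic group has a finite generating set for which the magnitude homology of the Cayley graph is concentrated on the diagonal, and we compute this homology over any commutative ring. In algebraic terms, the graded algebra associated with the word length filtration of the group algebra is Koszul. The result is deduced from a statement about words: for this generating set, the shortlex normal forms are defined by forbidding subwords of length two. As a corollary, every hyperbolic group has a finite complete rewriting system. The generating set is a slightly enlarged ball for a generic perturbation of a strongly hyperbolic metric.
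\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Leinster \cite{Leinster} associated with a graph a power series called its magnitude, and Hepworth and Willerton \cite{HW} expressed this series as the Euler characteristic of a bigraded homology theory $\MH_{n,\ell}$. They called a graph \emph{diagonal} if $\MH_{n,\ell}=0$ for $n\ne\ell$. For such a graph the magnitude determines the homology. Asao and Ivanov \cite{AI} showed that magnitude homology is a derived functor on the category of distance modules, and that for a finite graph it is a Tor functor over the distance algebra. Building on this, Ivanov and Mukoseev \cite{IM} identified diagonality of a finite graph with the Koszul property of that algebra. Asao \cite{AsaoF} extended the theory to finitely generated groups, where the magnitude is the inverse of the growth series. He also showed \cite{AsaoC} that the coarse homology of a locally finite diagonal graph is computed by a version of its path homology.

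This raises the question of which groups have a diagonal Cayley graph. The known examples come from special combinatorial structure, as in trees, complete graphs and their products \cite{HW}, or in median graphs \cite{BK}; see \cite{MNST} for further criteria. Diagonality is very sensitive to the generators. A diagonal graph that contains a cycle has girth at most four \cite{AHK}, so even the standard Cayley graph of a closed surface group of genus two is not diagonal. The purpose of this paper is to show that, with the right generators, Gromov hyperbolicity is enough.

We prove that every hyperbolic group $G$ has a finite symmetric generating set $S$ such that, for $\Gamma=\Cay(G,S)$ and any commutative ring $\KK$,
\[
\MH_{n,\ell}(\Gamma)\cong
\begin{cases}
(\KK G)^{b_n}, & n=\ell,\\
0, & n\neq \ell,
\end{cases}
\]
where $b_n$ counts the words of length $n$ in an explicit language (Theorem \ref{th:main}). The group may have torsion, and $S$ may be required to contain any given finite set. It follows that, over a field, the graded algebra associated with the word length filtration of $\KK G$ is Koszul. It also follows that the diagonal magnitude homology groups form a free resolution of the trivial $\KK G$-module, and that the growth series $W(q)$ satisfies
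\[
W(q)^{-1}=\sum_{n\ge 0}(-1)^n b_nq^n.
\]
The Koszul property can be viewed as a group-theoretic counterpart of the theorems of Backelin \cite{Backelin} and Eisenbud, Reeves and Totaro \cite{ERT} on high Veronese subrings of commutative rings.

These results follow from a theorem about words (Theorem \ref{th:normal}). The set $S$ can be ordered so that a word is the shortlex normal form of the element it represents if and only if each of its subwords of length two is. In particular, rules of the forms
\[
st\longrightarrow \varnothing,\hspace{1cm} st\longrightarrow u,\hspace{1cm} st\longrightarrow s't'
\]
constitute a finite complete rewriting system for $G$. To the best of our knowledge, it was an open problem whether every hyperbolic group has a finite complete rewriting system of any kind. Such systems were known for particular classes, among them surface groups \cite{Hermiller} and the groups of virtually fibred closed hyperbolic $3$-manifolds \cite{HS}. The classical results for all hyperbolic groups are weaker. Dehn's algorithm is only guaranteed to be confluent on words representing the identity. The shortlex normal forms are a regular language for any generating set \cite{Cannon,Epstein}, but this does not bound the length of the rules. Hyperbolic groups also act geometrically on Helly graphs \cite{Lang,Helly}, which have good local normal forms, but those graphs need not be Cayley graphs.

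The normal form is greedy, as in Garside theory (see \cite{DG}): each step goes as far towards the target as it can. For this to work, a point that is closer to the target than a nearby competitor must be able to reach, in one step, every point near the target that the competitor can reach. If $S$ is a large ball for a strongly hyperbolic metric in the sense of Nica and \v{S}pakula \cite{NS}, this holds up to an exponentially small error. Metrics with such an error estimate go back to Mineyev and Yu \cite{MY}. However, an error of any size can break confluence, and the main point of the paper is to remove it. We perturb the metric so that only boundedly many nearby points can be almost equally close to a target. This step uses a dimension count of the kind familiar from embedding theory \cite{SYC}. We then enlarge the ball by adding all near ties, and show that the enlargement stays within distance one of the ball. The resulting set has a gap along its boundary which absorbs the error.

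\section{Background from the geometry of hyperbolic groups}

Throughout the paper $G$ is a hyperbolic group in the sense of Gromov \cite{Gromov}.

\subsection{Strongly hyperbolic metrics}
For a left-invariant pseudometric $d$ on $G$ we write
\[
|g|=d(1,g),\hspace{8mm} B(r)=\{g : |g|\le r\},\hspace{8mm} (x|y)_o=\tfrac12\big(d(o,x)+d(o,y)-d(x,y)\big),
\]
and $(x|y)=(x|y)_1$. Note that $|g^{-1}|=|g|$ and $0\le (x|y)_o\le d(o,x)$. The following known statement is the only nontrivial fact about hyperbolic groups that we use.

\begin{theorem}[\cite{BHM,NS}]\label{th:metric}
There are a left-invariant pseudometric $d$ on $G$ and an integer $\kappa\ge1$ with the following properties.
\begin{itemize}
\item[(M1)] All balls $B(r)$ are finite.
\item[(M2)] For $x,y\in G$ and $0\le t\le d(x,y)$ there is $z\in G$ such that $d(x,z)\le t+\kappa$ and $d(z,y)\le d(x,y)-t+\kappa$.
\item[(M3)] $e^{-(x|y)_o}\le e^{-(x|z)_o}+e^{-(z|y)_o}$ for all $o,x,y,z\in G$.
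\end{itemize}
\end{theorem}
\begin{proof}
If $G$ is non-elementary, take the Green metric of the simple random walk on a Cayley graph. It is quasi-isometric to the word metric, and it is additive along word geodesics up to a bounded error \cite{BHM}. This gives (M1) and (M2). It is strongly hyperbolic \cite{NS}, which means that a positive multiple of it satisfies (M3). If $G$ is infinite and virtually cyclic, it acts properly and cocompactly by isometries on $\RR$, and we take $d(x,y)=|x\cdot 0-y\cdot 0|$. If $G$ is finite, we take $d=0$.
\end{proof}

We fix $d$ and $\kappa$ from now on. By (M2) with $t=\kappa+1$, an element $g$ with $|g|>2\kappa+1$ is a product $zg'$ with $|z|\le 2\kappa+1$ and $|g'|\le|g|-1$. Hence $B(2\kappa+1)$ generates $G$, and for integers $n\ge1$ we have
\begin{equation}\label{eq:growth}
\# B(n)\le\lambda^n,\hspace{1cm}\text{where } \lambda=\# B(2\kappa+1).
\end{equation}
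It also follows from (M2) that for $0\le t\le|g|$ there is $p\in G$ such that
\begin{equation}\label{eq:prefix}
|p|\le t+\kappa,\hspace{1cm}(p|g)\ge t-\kappa.
\end{equation}
Indeed, the point given by (M2) satisfies $|p|\ge|g|-d(p,g)\ge t-\kappa$.

\subsection{Gromov products}
Since $\log 2<1$, property (M3) implies
\begin{equation}\label{eq:hyp}
(x|y)_o\ge\min\{(x|z)_o,(z|y)_o\}-1.
\end{equation}
We recall two standard consequences.

\begin{lemma}\label{lemma:fellow}
If $(x|y)_p\le a$ and $(x|y)_q\le a$, then
\[
d(p,q)\le|d(x,p)-d(x,q)|+2a+2.
\]
\end{lemma}
\begin{proof}
Inequality \eqref{eq:hyp} can be rewritten as
\[
d(p,q)+d(x,y)\le\max\{d(x,p)+d(q,y),\ d(x,q)+d(p,y)\}+2.
\]
It remains to substitute $d(q,y)\le d(x,y)-d(x,q)+2a$ and the same inequality for $p$.
\end{proof}

\begin{lemma}\label{lemma:chain}
Let $x_0,\dots,x_n\in G$. Assume that $(x_{i-1}|x_{i+1})_{x_i}\le a$ and $d(x_{i-1},x_i)>2a+2$ for $0<i<n$. Then $(x_0|x_{i+1})_{x_i}\le a+1$ for $0<i<n$. In particular, if $n\ge2$, then $x_n\ne x_0$.
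\end{lemma}
\begin{proof}
The case $i=1$ is clear. For $i>1$ the inductive hypothesis gives
\[
(x_0|x_{i-1})_{x_i}=d(x_{i-1},x_i)-(x_0|x_i)_{x_{i-1}}>a+1.
\]
By \eqref{eq:hyp}, the smaller of $(x_{i-1}|x_0)_{x_i}$ and $(x_0|x_{i+1})_{x_i}$ is at most $a+1$, so the second one is. Summing over $i$, we obtain $d(x_0,x_n)\ge\sum_{i=1}^{n-1}(d(x_{i-1},x_i)-2a-2)$, which is positive for $n\ge2$.
\end{proof}

\subsection{The visual metric}
Set $v(x,y)=e^{-(x|y)}$ for $x\ne y$, and $v(x,x)=0$. By (M3), this is a metric on $G$. Below, the word ``Lipschitz'' always refers to $v$.

\begin{lemma}\label{lemma:visual}
For $s,x,y\in G$ and an integer $k\ge0$ the following holds.
\begin{enumerate}
\item $v(sx,sy)\le e^{|s|}v(x,y)$.
\item $v(x,xs)\le e^{|s|-|x|}$.
\item The function $x\mapsto|sx|-|x|$ is $2e^{|s|}$-Lipschitz.
\item For every $g\in G$ there is $h\in B(k+2\kappa)$ such that $v(g,h)\le e^{-k}$.
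\end{enumerate}
\end{lemma}
\begin{proof}
The first two statements follow from $(sx|sy)=(x|y)_{s^{-1}}\ge(x|y)-|s|$ and $(x|xs)\ge|x|-|s|$. For (3), note that $|sx|-|x|=|s|-2(s^{-1}|x)$, and that (M3) gives
\[
\big|e^{-(s^{-1}|x)}-e^{-(s^{-1}|y)}\big|\le v(x,y).
\]
Both Gromov products lie in $[0,|s|]$, so they differ by at most $e^{|s|}v(x,y)$. For (4), take $h=g$ if $|g|<k+\kappa$, and otherwise use \eqref{eq:prefix} with $t=k+\kappa$.
\end{proof}

\section{Generating sets with a gap}

\subsection{Ties}
For a function $\varphi:G\to[0,1]$ we set
\begin{equation}\label{eq:alpha}
\alpha_g(s)=|sg|-|g|+\varphi(sg)-\varphi(g).
\end{equation}
This number compares the points $s^{-1}$ and $1$ as starting points for reaching the target $g$. We want to choose $\varphi$ so that it is small for only boundedly many $s$. If $\varphi$ is $\Lambda$-Lipschitz and $|s|\le\mu$, then by Lemma \ref{lemma:visual} the function $g\mapsto\alpha_g(s)$ is Lipschitz with constant
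\begin{equation}\label{eq:L}
L=2e^\mu+\Lambda(e^\mu+1).
\end{equation}

A Lipschitz function cannot separate $g$ from $sg$ when these points are very close in the visual metric. The first lemma shows that there are few ties of this kind. Set $N_0=\# B(4\kappa+12)$.

\begin{lemma}\label{lemma:cluster}
For every finite set $F\subseteq G$ there is $r>0$ such that, for every $g\in G$, at most $N_0$ elements $s\in F$ satisfy
\begin{equation}\label{eq:cluster}
\big||sg|-|g|\big|\le2,\hspace{1cm}v(g,sg)<r.
\end{equation}
\end{lemma}
\begin{proof}
Choose $\mu\ge 0$ with $F\subseteq B(\mu)$, and set $\theta=\mu+\kappa+1$ and $r=e^{-\theta}$. If $s\neq1$ satisfies \eqref{eq:cluster}, then $|g|\ge(g|sg)>\theta$. So we may assume that $|g|>\theta$. By \eqref{eq:prefix} there is $p$ with $|p|\le\theta+\kappa$ and $(p|g)\ge\theta-\kappa$.

Let $s\in F\setminus\{1\}$ satisfy \eqref{eq:cluster}. Since $v(p,g)\le e^{-\mu-1}$, Lemma \ref{lemma:visual}(3) gives $\big||sp|-|p|\big|\le3$. Therefore
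\[
(sp|sg)=\tfrac12\big(|sp|+|sg|-d(p,g)\big)\ge(p|g)-\tfrac52.
\]
Applying \eqref{eq:hyp} twice, we get
\[
(p|sp)\ge\min\{(p|g),(g|sg),(sg|sp)\}-2\ge\theta-\kappa-\tfrac92.
\]
Hence
\[
|p^{-1}sp|=|p|+|sp|-2(p|sp)\le 2(\theta+\kappa)+3-2(\theta-\kappa)+9=4\kappa+12.
\]
Thus all solutions of \eqref{eq:cluster} in $F$, including $s=1$, lie in $pB(4\kappa+12)p^{-1}$.
\end{proof}

Fix an integer $D\ge1$ with $e^D>\lambda$, and set $N=DN_0$. It is essential that this number does not depend on the set $F$ in the next proposition.

\begin{proposition}\label{prop:generic}
For every finite set $F\subseteq G$ there are a Lipschitz function $\varphi:G\to[0,1]$ and a number $0<\eta\le\frac12$ such that
\[
\#\{s\in F : |\alpha_g(s)|\le\eta\}\le N\hspace{8mm}\text{for all }g\in G.
\]
\end{proposition}
\begin{proof}
Choose $\mu\ge0$ with $F\subseteq B(\mu)$, and let $r$ be the number given by Lemma \ref{lemma:cluster} for the set $FF^{-1}$. By Lemma \ref{lemma:visual}(4) there are $z_1,\dots,z_m\in G$ such that every element is within visual distance $r/8$ of one of them. Set
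\[
\chi_j(x)=\max\{0,\,1-4v(x,z_j)/r\},\hspace{1cm}\varphi=\frac1m\sum_{j=1}^m\tau_j\chi_j,
\]
where $\tau_1,\dots,\tau_m$ are independent random variables, uniform on $[0,1]$. The function $\varphi$ always takes values in $[0,1]$ and is $4/r$-Lipschitz. Let $L$ be the constant \eqref{eq:L} for $\Lambda=4/r$.

For every $x$ there is $j$ with $\chi_j(x)\ge\frac12$. Hence the random variable $\varphi(x)$ has a density bounded by $2m$. If $v(x,y)\ge r/2$, then no $\chi_j$ is nonzero at both $x$ and $y$. Hence the values of $\varphi$ at points with pairwise visual distances at least $r/2$ are independent.

Let $k\geq 1$ be an integer. Call a tuple $(h,s_0,\dots,s_D)\in B(k+2\kappa)\times F^{D+1}$ \emph{bad} if
\[
v(s_ih,s_jh)\ge r/2\ \text{ for }i\ne j,\hspace{8mm}|\alpha_h(s_i)-\alpha_h(s_0)|\le(2L+2)e^{-k}\ \text{ for all }i.
\]
Given $\varphi(s_0h)$, the second condition confines each of $\varphi(s_1h),\dots,\varphi(s_Dh)$ to an interval of length $(4L+4)e^{-k}$. So by \eqref{eq:growth} the probability that a bad tuple exists is at most
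\[
\lambda^{k+2\kappa}\,(\# F)^{D+1}\,\big(2m(4L+4)e^{-k}\big)^D.
\]
This tends to zero as $k\to\infty$, because $e^D>\lambda$. Fix $k$ such that it is less than $1$ and $2e^{\mu-k}\le r/2$. Fix $\varphi$ with no bad tuples, and set $\eta=e^{-k}$.

Assume that for some $g$ the set $E=\{s\in F:|\alpha_g(s)|\le\eta\}$ has more than $DN_0$ elements. For $s,s'\in E$ we have $\big||s'g|-|sg|\big|\le2\eta+1\le2$. Lemma \ref{lemma:cluster}, applied to the element $sg$, shows that for each $s\in E$ at most $N_0$ elements $s'\in E$ satisfy $v(sg,s'g)<r$. So we can choose $s_0,\dots,s_D\in E$, one after another, such that $v(s_ig,s_jg)\ge r$ for $i\ne j$. Take $h\in B(k+2\kappa)$ with $v(g,h)\le e^{-k}$. Then
\[
v(s_ih,s_jh)\ge r-2e^{\mu-k}\ge r/2\ \text{ for }i\neq j,\hspace{8mm}|\alpha_h(s_i)-\alpha_h(s_0)|\le2\eta+2Le^{-k}.
\]
Thus $(h,s_0,\dots,s_D)$ is bad, a contradiction.
\end{proof}

\subsection{The perturbed length}
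For a Lipschitz function $\varphi:G\to[0,1]$ we define
\[
\rho(g)=|g|+\varphi(g)+\varphi(g^{-1}).
\]
Then
\begin{equation}\label{eq:rho}
\rho(g^{-1})=\rho(g),\hspace{1cm}|g|\le\rho(g)\le|g|+2.
\end{equation}
The two ends of a long element contribute to $\rho$ almost independently.

\begin{lemma}\label{lemma:additive}
For fixed $s,t\in G$ the number
\[
\varepsilon_g(s,t)=\rho(sgt)-\rho(g)-\alpha_g(s)-\alpha_{g^{-1}}(t^{-1})
\]
tends to zero as $|g|\to\infty$.
\end{lemma}
\begin{proof}
By the definitions,
\begin{align*}
\rho(sgt)-\rho(gt)&=\alpha_{gt}(s)+\varphi\big((gt)^{-1}s^{-1}\big)-\varphi\big((gt)^{-1}\big),\\
\rho(gt)-\rho(g)&=\alpha_{g^{-1}}(t^{-1})+\varphi(gt)-\varphi(g).
\end{align*}
By Lemma \ref{lemma:visual}(2), the distances $v(g,gt)$ and $v((gt)^{-1},(gt)^{-1}s^{-1})$ tend to zero. The claim follows because $\varphi$ and $g\mapsto\alpha_g(s)$ are Lipschitz.
\end{proof}

\subsection{Construction of the generating set}

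\begin{theorem}\label{th:gap}
For every $C>0$ there are a function $\rho:G\to\RR$ satisfying \eqref{eq:rho} and a number $\delta>0$ such that, for every sufficiently large $R$, there is a set $S=S^{-1}\subseteq G$ with the following properties.
\begin{itemize}
\item[(S1)] $B(R-2)\subseteq S\subseteq B(R+1)$.
\item[(S2)] If $g\in S$, $s\in B(C)$ and $\rho(sg)\le\rho(g)+\delta$, then $sg\in S$.
\item[(S3)] If $|g|\ge R/2$ and $s,t\in B(C)$, then
\[
|\rho(sgt)-\rho(sg)-\rho(gt)+\rho(g)|\le\delta.
\]
\end{itemize}
\end{theorem}
\begin{proof}
Set $M=N^2$ and $F=B(MC)$. Take $\varphi$ and $\eta$ from Proposition \ref{prop:generic}, let $\rho$ be the corresponding perturbed length, and set $\delta=\eta/(2M^2)$. Since $F$ is finite, Lemma \ref{lemma:additive} shows that for all sufficiently large $R\ge6$ we have
\begin{equation}\label{eq:error}
|\varepsilon_g(s,t)|\le\delta/3\hspace{8mm}\text{for }|g|\ge R/2\text{ and }s,t\in F.
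\end{equation}
The expression in (S3) equals $\varepsilon_g(s,t)-\varepsilon_g(s,1)-\varepsilon_g(1,t)$, so (S3) holds.

A \emph{move} replaces $g$ by an element $g'\in B(C)g\cup gB(C)$ with $\rho(g')\le\rho(g)+\delta$. Let $S$ be the set of elements that can be obtained from $\{g:\rho(g)\le R\}$ by finitely many moves. Then $S$ satisfies (S2), and by \eqref{eq:rho} it is symmetric and contains $B(R-2)$. It remains to prove that $\rho\le R+1$ on $S$.

Assume the contrary, and take a shortest sequence of moves $g_0,g_1,\dots,g_n$ with $\rho(g_0)\le R$ and $\rho(g_n)>R+1$. Its terms are distinct, and $\rho(g_i)>R$ for $i\ge1$. Since $\rho(g_0)\ge\rho(g_1)-\delta$, all the terms satisfy $|g_i|\ge R-3\ge R/2$.

Divide the moves into consecutive blocks of $M$ moves and a remainder of fewer than $M$ moves. If some move of a block decreases $\rho$ by more than $M\delta$, then the block as a whole decreases $\rho$. This cannot happen for all blocks, since otherwise $\rho(g_n)\le R+M\delta\le R+1$. So there is a block in which each move changes $\rho$ by at most $M\delta$ in absolute value.

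Let $g$ be the first term of this block. Its $M+1$ terms can be written as $s_igt_i$ for $0\le i\le M$, where $s_0=t_0=1$, all $s_i,t_i$ lie in $F$, and each move changes only one of the two factors $s_i,t_i$. By \eqref{eq:error}, each move changes one of the numbers $\alpha_g(s_i)$ and $\alpha_{g^{-1}}(t_i^{-1})$ by at most $M\delta+2\delta/3\le2M\delta$, and does not change the other. Hence for all $i$
\[
|\alpha_g(s_i)|\le2M^2\delta=\eta,\hspace{1cm}|\alpha_{g^{-1}}(t_i^{-1})|\le\eta.
\]
By Proposition \ref{prop:generic} there are at most $N$ possible values of $s_i$ and at most $N$ possible values of $t_i$. But the $N^2+1$ elements $s_igt_i$ are distinct, a contradiction.
\end{proof}

\section{Normal forms}

\subsection{Normal words}\label{subsec:normal}
Let $S$ be a finite symmetric generating set containing $1$, and fix a total order on $\bar S=S\setminus\{1\}$. We order the words in the alphabet $\bar S$ first by length, and words of equal length by the last letter at which they differ. This is a well-order compatible with concatenation. It is the shortlex order read from the right; inverting all words converts the statements below into statements about the usual shortlex order.

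A two-letter word $st$ is \emph{normal} if it is the least word representing its value in $G$. This means that
\begin{equation}\label{eq:normal}
st\notin S,\hspace{8mm}\text{and}\hspace{8mm}t\le t'\ \text{ whenever }\ st=s't'\ \text{ with }\ s',t'\in S.
\end{equation}
Here $s'$ and $t'$ are automatically different from $1$, because $st\notin S$. A word is \emph{normal} if all its two-letter subwords are normal. A \emph{normal path} is a sequence $x_0,\dots,x_n\in G$ such that the elements $x_{i-1}^{-1}x_i$ lie in $\bar S$ and form a normal word.

In the rest of this section we use a particular set $S$. Put
\[
c=2\kappa+5,\hspace{1cm}C=15c+15.
\]
Take $\rho$ and $\delta$ from Theorem \ref{th:gap} for this $C$, and take $S$ from the same theorem for a sufficiently large $R>6c+3$. By (S1) the set $S$ is finite and generates $G$. We order $\bar S$ in any way such that $\rho(s)<\rho(t)$ implies $s<t$.

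\begin{lemma}\label{lemma:triple}
If $x,y,z$ is a normal path, then $R-c\le d(x,y)\le R+1$ and $(x|z)_y\le c$.
\end{lemma}
\begin{proof}
Since $x^{-1}z\notin S$, we have $d(x,z)>R-2$. By (M2) there is $u$ such that
\[
d(x,u)\le R-2,\hspace{1cm}d(u,z)\le d(x,z)-R+2+2\kappa.
\]
Then $x^{-1}u\in S$. If $d(u,z)\le R-2$, then $u^{-1}z\in S$ as well. In this case \eqref{eq:normal} gives $\rho(y^{-1}z)\le\rho(u^{-1}z)$, and so $d(y,z)\le d(u,z)+2$. Otherwise $d(y,z)\le R+1<d(u,z)+3$. In both cases
\[
d(y,z)\le d(x,z)-R+c.
\]
The triangle inequality now gives $d(x,y)\ge R-c$. Since $d(x,y)\le R+1$, we also get $2(x|z)_y\le c+1$.
\end{proof}

Since $R-c>2c+2$, Lemma \ref{lemma:chain} applies with $a=c$ to every normal path. This proves the following.

\begin{corollary}\label{cor:loop}
A nonempty normal word does not represent the identity.
\end{corollary}

It also shows that a normal path $o,y_1,y_2,z$ satisfies
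\begin{equation}\label{eq:three}
2R-4c\le d(o,y_2)\le2R+2,\hspace{1cm}(o|z)_{y_2}\le c+1.
\end{equation}

\subsection{Short normal paths}

\begin{proposition}\label{prop:three}
Two normal words of length at most three that represent the same element are equal.
\end{proposition}
\begin{proof}
For words of length at most two this holds by definition. So let $o,y_1,y_2,z$ be a normal path, and consider a second normal path from $o$ to $z$ with at most three steps. By \eqref{eq:three},
\[
d(o,z)\ge2R-6c-2>R+1,
\]
so the second path has at least two steps. It is therefore either $o,x_1,x_2$ with $x_2=z$, or $o,x_1,x_2,z$.

\emph{Step 1: the two paths are close.} We claim that
\begin{equation}\label{eq:close}
d(x_2,y_2)\le6c+6,\hspace{1cm}d(x_1,y_1)\le C.
\end{equation}
If the second path has three steps, then $x_2$ also satisfies \eqref{eq:three}, and Lemma \ref{lemma:fellow} gives $d(x_2,y_2)\le(4c+2)+2(c+1)+2=6c+6$. If it has two steps, then $d(o,z)\le2R+2$, and
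\[
d(y_2,z)=d(o,z)-d(o,y_2)+2(o|z)_{y_2}\le6c+4.
\]
In both cases Lemma \ref{lemma:triple} gives
\[
(o|y_2)_{y_1}\le c,\hspace{8mm}(o|y_2)_{x_1}\le(o|x_2)_{x_1}+d(x_2,y_2)\le7c+6,
\]
and $|d(o,x_1)-d(o,y_1)|\le c+1$. By Lemma \ref{lemma:fellow}, $d(x_1,y_1)\le(c+1)+2(7c+6)+2=C$.

\emph{Step 2: $y_1^{-1}x_2\in S$.} Set
\[
g=y_1^{-1}y_2,\hspace{1cm}s=x_1^{-1}y_1,\hspace{1cm}t=y_2^{-1}x_2.
\]
Then $s,t\in B(C)$ by \eqref{eq:close}, and
\[
sg=x_1^{-1}y_2,\hspace{1cm}gt=y_1^{-1}x_2,\hspace{1cm}sgt=x_1^{-1}x_2.
\]
The elements $g$ and $sgt$ lie in $S$. Lemma \ref{lemma:triple}, applied to $y_1,y_2,z$, gives $|g|\ge R-c\ge R/2$.

We have $\rho(g)\le\rho(sg)$. Indeed, if $sg\in S$, this follows from \eqref{eq:normal} for the normal path $o,y_1,y_2$, because $o^{-1}y_2=(o^{-1}x_1)(sg)$. If $sg\notin S$, it follows from (S2). Now (S3) gives
\[
\rho(gt)\le\rho(sgt)+\rho(g)-\rho(sg)+\delta\le\rho(sgt)+\delta.
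\]
Since $sgt\in S$ and $gt=s^{-1}(sgt)$, property (S2) shows that $gt\in S$.

\emph{Step 3.} The path $y_1,y_2,z$ is normal, so $y_1^{-1}z\notin S$. By Step 2 we obtain $x_2\ne z$, and the second path has three steps. The factorization $y_1^{-1}z=(y_1^{-1}x_2)(x_2^{-1}z)$ and \eqref{eq:normal} give $y_2^{-1}z\le x_2^{-1}z$. Exchanging the two paths gives the opposite inequality. Hence $x_2=y_2$, and then $x_1=y_1$ by the case of length two.
\end{proof}

\subsection{The rewriting system}
The terminology of rewriting systems is recalled in the Appendix.

\begin{theorem}\label{th:normal}
Let $G$ be a hyperbolic group. Then every finite subset of $G$ is contained in a finite symmetric generating set $S\ni1$ with a total order on $\bar S$ such that the following holds.
\begin{enumerate}
\item Every element of $G$ is represented by exactly one normal word. This word is the least word representing the element; in particular, it is geodesic.
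\item The rules that replace each non-normal two-letter word by the least word with the same value form a finite complete rewriting system for $G$.
\end{enumerate}
\end{theorem}
\begin{proof}
Take the ordered set $S$ of Subsection \ref{subsec:normal}, with $R$ so large that $B(R-2)$ contains the given subset. Corollary \ref{cor:loop} and Proposition \ref{prop:three} are the two assumptions of Lemma \ref{lemma:rewriting}.
\end{proof}

\section{Magnitude homology of a hyperbolic group}

\subsection{Magnitude homology of a Cayley graph}
Let $\KK$ be a commutative ring, $S$ a finite symmetric generating set of $G$, and $\Gamma=\Cay(G,S)$ the graph in which $x$ is adjacent to $xs$ for $s\in\bar S$. Denote the word length by $\|g\|$. The module $\MC_{n,\ell}(\Gamma)$ is freely generated by the tuples $(x_0,\dots,x_n)$ such that
\[
x_{i-1}\ne x_i,\hspace{1cm}\sum_{i=1}^n\|x_{i-1}^{-1}x_i\|=\ell.
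\]
The differential is the alternating sum of the deletions of points, where a deletion that lowers $\ell$ is set to zero. Its homology is the magnitude homology $\MH_{n,\ell}(\Gamma)$. By \cite[\S4.3]{AI}, it is the degree $\ell$ part of the $n$-th derived functor of coinvariants, evaluated at the trivial distance module.

The role of the distance algebra of \cite{AI} is played here by the graded algebra $A$ associated with the word length filtration of $\KK G$. It has a basis of elements $[g]$ of degree $\|g\|$, and
\[
[g]\cdot[h]=\begin{cases}[gh],&\|gh\|=\|g\|+\|h\|,\\0,&\text{otherwise.}\end{cases}
\]
The differential of $\MC_{\bullet,\ell}(\Gamma)$ preserves $x_0$. Setting $g_i=x_{i-1}^{-1}x_i$ identifies the summand with $x_0=1$ with the degree $\ell$ part $\mathrm{Bar}_{\bullet,\ell}$ of the reduced bar complex of $A$. The group $G$ permutes the summands freely and transitively, so there is an isomorphism of $\KK G$-modules
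\begin{equation}\label{eq:tor}
\MH_{n,\ell}(\Gamma)\cong\KK G\otimes_\KK\Tor^A_{n,\ell}(\KK,\KK).
\end{equation}

\subsection{Diagonality}
For an ordered generating set, let $b_n$ be the number of words of length $n$ in $\bar S$ that have no normal two-letter subword. Thus $b_0=1$ and $b_1=\#\bar S$.

\begin{theorem}\label{th:main}
Let $G$ be a hyperbolic group, $S$ a generating set as in Theorem \ref{th:normal}, and $\Gamma=\Cay(G,S)$. Then, for any commutative ring $\KK$, we have $\MH_{n,\ell}(\Gamma)=0$ for $n\ne\ell$, and $\MH_{n,n}(\Gamma)$ is a free $\KK G$-module of rank $b_n$. In particular, $\Gamma$ is diagonal.
\end{theorem}
\begin{proof}
We use the filtration argument of Priddy \cite{Priddy}; compare the matchings of Gu \cite{Gu}. The case $\ell=0$ is clear, so let $\ell\ge1$. To a generator $[g_1|\dots|g_n]$ of $\mathrm{Bar}_{n,\ell}$ we assign the concatenation $w=s_1\dots s_\ell$ of the normal words of $g_1,\dots,g_n$, and the set $J\subseteq\{1,\dots,\ell-1\}$ of the $n-1$ positions at which they meet. Call a position $j$ of $w$ \emph{good} if $s_js_{j+1}$ is normal. By Theorem \ref{th:normal}, this assignment is a bijection onto the set of pairs $(w,J)$ such that $J$ contains all the positions of $w$ that are not good.

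Consider the term of the differential that merges two factors at $j\in J$. If $j$ is good, the concatenation of their normal words is normal, hence geodesic, and the term is $\pm(w,J\setminus\{j\})$. If $j$ is not good, the term is either zero or a generator whose word is strictly smaller than $w$. So the order on words defines a finite filtration of $\mathrm{Bar}_{\bullet,\ell}$ by subcomplexes, with one quotient $Q_w$ for each word $w$ of length $\ell$.

Identify $J$ with a monomial in the exterior algebra on $e_1,\dots,e_{\ell-1}$. Then the differential of $Q_w$ is, up to an overall sign, the sum of the contractions with $e_j$ over the good positions $j$. If $w$ has a good position $j$, multiplication by $\pm e_j$ is a contracting homotopy of $Q_w$. If it has none, $Q_w$ is $\KK$ placed in homological degree $\ell$. Therefore the homology of $\mathrm{Bar}_{\bullet,\ell}$ is concentrated in degree $\ell$, where it is an iterated extension of $b_\ell$ copies of $\KK$. The theorem follows from \eqref{eq:tor}.
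\end{proof}

In the following corollaries $S$ and $\Gamma$ are as in Theorem \ref{th:main}.

\begin{corollary}
If $\KK$ is a field, the algebra $A$ is Koszul. Its Yoneda algebra $\Ext_A(\KK,\KK)$ has generators $\xi_s$ for $s\in\bar S$ and defining relations
\[
\sum_{s,t\in\bar S:\ st=g}\xi_s\xi_t=0,\hspace{1cm}\|g\|=2.
\]
\end{corollary}
\begin{proof}
The first claim is the vanishing of $\Tor^A_{n,\ell}(\KK,\KK)$ for $n\ne\ell$. The Yoneda algebra of a Koszul algebra is its quadratic dual \cite{Priddy}, and the displayed sums span the annihilator of the kernel of $A_1\otimes A_1\to A_2$.
\end{proof}

\begin{corollary}
The growth series $W(q)=\sum_{g\in G}q^{\|g\|}$ satisfies
\[
W(q)^{-1}=\sum_{n\ge0}(-1)^nb_nq^n.
\]
\end{corollary}
\begin{proof}
The graded Euler characteristic of the bar complex of $A$ is $\sum_n(1-W(q))^n=W(q)^{-1}$.
\end{proof}

\subsection{Path homology and group homology}
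Let $C_\bullet$ be the normalized complex of all tuples $(x_0,\dots,x_n)$ of elements of $G$, with the usual simplicial differential. It is a resolution of $\KK$. Filtering it by $\ell$ gives the magnitude-path spectral sequence, with $E^1_{p,q}=\MH_{p+q,p}(\Gamma)$. Asao \cite{AsaoP} showed that the row $q=0$ of this page is the path chain complex $\Omega_\bullet(\Gamma)$.

\begin{corollary}\label{cor:resolution}
The complex $\Omega_\bullet(\Gamma)$ is a resolution of $\KK$ by free $\KK G$-modules of ranks $b_n$. In particular, for any $\KK G$-module $V$ we have
\[
H_n(G,V)\cong H_n(\Omega_\bullet(\Gamma)\otimes_{\KK G}V).
\]
\end{corollary}
\begin{proof}
The filtration is $G$-invariant, exhaustive and bounded below, so the spectral sequence converges to $H_*(C_\bullet)=\KK$. By Theorem \ref{th:main}, its first page is concentrated in the row $q=0$ and consists of free $\KK G$-modules of ranks $b_n$.
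\end{proof}

\begin{remark}
The same argument shows that any group with a locally finite diagonal Cayley graph is of type $FP_\infty$. So Theorem \ref{th:main} does not extend to all finitely presented groups. We do not know whether it extends to all CAT(0) groups. The construction does not assert that balls in a word metric can be used as the sets $S$, and we have not estimated the size of $S$.
\end{remark}

\section{Appendix. Rewriting systems}

A \emph{rewriting system} on a finite alphabet is a set of rules $u\to u'$, where $u$ and $u'$ are words. A \emph{reduction} replaces a subword $u$ by $u'$. The system is \emph{complete} if there is no infinite sequence of reductions and every word reduces to exactly one irreducible word. It is a system \emph{for} a group $G$ if the monoid presented by the relations $u=u'$ is $G$. The following lemma is a special case of the critical pair criterion \cite{BO}. We include the proof, in the notation of Subsection \ref{subsec:normal}.

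\begin{lemma}\label{lemma:rewriting}
Let $S\ni1$ be a finite symmetric generating set of a group $G$, with a total order on $\bar S$. Assume that no nonempty normal word represents $1$, and that distinct normal words of length at most three represent distinct elements. Then both conclusions of Theorem \ref{th:normal} hold.
\end{lemma}
\begin{proof}
A reduction preserves the value of a word in $G$ and makes the word smaller. So there is no infinite sequence of reductions. The irreducible words are exactly the normal words.

We prove by induction on the order that a word $w$ reduces to only one normal word. It is enough to show that any two words obtained from $w$ by one reduction can be reduced to a common word. If the two reductions occur at the same place, they coincide. If they occur at disjoint places, they commute. Otherwise they occur inside a subword $stu$ of length three. The two results of reducing $stu$ reduce further to normal words of length at most three with the same value, and these are equal by assumption. Thus the system is complete.

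The monoid presented by the rules is a group, because $ss^{-1}\to\varnothing$ is a rule for every $s\in\bar S$. It maps onto $G$, and the kernel is trivial, because no nonempty normal word represents $1$. So this monoid is $G$, and every element of $G$ is represented by exactly one normal word. Finally, the least word representing an element is irreducible, so it is this normal word.
\end{proof}

\end{document}
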